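\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\sfd}{{\sf d}}
\newcommand{\hk}{{\sf k}}
\newcommand{\VV}{\mathcal V}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Optimal rates of convergence to the Euclidean tangent in $\RCD(K,N)$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

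\begin{abstract}
We determine how fast an $\RCD(K,N)$-space of essential dimension $n$ approaches its Euclidean tangent at almost every point. The Gromov-Hausdorff distance between the ball of radius $r$ and the Euclidean one is $O(r^3)$ if $n\le2$ or $n=N$, is $o(r^3\log\frac1r)$ if $n=3<N$, and is $o(r^{n/(n-2)})$ if $4\le n<N$. We also find the best modulus for the bi-Lipschitz constants in the rectifiability theorem. Examples show that these rates are optimal for all $2\le n\le N$.
\end{abstract}

\tableofcontents

\section{Introduction}

Cheeger-Colding \cite{CC97} showed that a limit of manifolds with a common lower Ricci bound becomes Euclidean under magnification at almost every point, and Colding-Naber \cite{CN} that the dimension found in this way is almost everywhere the same. The synthetic counterparts of these limits are the infinitesimally Hilbertian $\CD^*(K,N)$-spaces, now called $\RCD(K,N)$-spaces.

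For these spaces Gigli-Mondino-Rajala \cite{GMR} proved that at almost every point \emph{some} sequence of blow-ups converges to a Euclidean space. Mondino-Naber \cite{MN} obtained convergence of the whole family of blow-ups, and covered the space, up to a null set, by pieces $(1+\eps)$-bi-Lipschitz to subsets of Euclidean spaces. Bru\`e-Semola \cite{BS} then proved that the dimension $n\le N$ of the tangent is almost everywhere constant. It is called the essential dimension.

These theorems come with no rate. On a smooth manifold, by contrast, a ball of radius $r$ is $O(r^3)$-close and $(1+O(r^2))$-bi-Lipschitz to a Euclidean ball. Information beyond the tangent is available for Alexandrov spaces, see \cite{AB,Li}, and for the volume of balls in non-collapsed $\RCD$ spaces, see \cite{BMS}. On the other hand, Hupp-Naber-Wang \cite{HNW} showed that a collapsed Ricci limit may have topological defects in every open set. Here we find exactly how much of the two smooth estimates survives.

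Let $\BB_r$ be the ball of radius $r$ in $\R^n$. For $x\in X$ and $F\subset X$ put
\[
D(x,r):=\sfd_{GH}(B_r(x),\BB_r),\qquad
\cc(F):=\inf\big\{\Lip(\iota)\Lip(\iota^{-1})\ :\ \iota:F\to\R^n\text{ injective}\big\},
\]
with $\cc(F):=1$ if $F$ is a point. For $n\ge3$ define
\[
\omega(r):=\begin{cases}r^3\log\frac1r&\text{if }n=3,\\ r^{n/(n-2)}&\text{if }n\ge4,\end{cases}
\qquad\qquad
\beta(r):=\begin{cases}r^2\log\frac1r&\text{if }n=3,\\ r^{4/(n-1)}&\text{if }n\ge4.\end{cases}
\]

\begin{theorem}[Rate of convergence]\label{thm:rate}
Let $K\in\R$, $1\le N<\infty$ and let $(X,\sfd,\mm)$ be an $\RCD(K,N)$-space of essential dimension $n\ge1$. Then for $\mm$-a.e.\ $x\in X$, as $r\downarrow0$,
\[
D(x,r)=\begin{cases}O(r^3)&\text{if }n\le2\text{ or }n=N,\\ o(\omega(r))&\text{if }3\le n<N.\end{cases}
\]
\end{theorem}

\begin{theorem}[Rate of rectifiability]\label{thm:rect}
Under the same assumptions, $\mm$-almost all of $X$ is covered by countably many compact sets $F$ such that, as $r\downarrow0$,
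\[
\sup_{x\in F}\cc\big(F\cap B_r(x)\big)=\begin{cases}1+O(r^2)&\text{if }n\le2\text{ or }n=N,\\ 1+o(\beta(r))&\text{if }3\le n<N.\end{cases}
\]
\end{theorem}

For $n\ge2$ the round sphere shows that the first line of each statement is optimal. The second lines are optimal as well.

\begin{theorem}[Optimality]\label{thm:sharp}
Let $3\le n<N$ and let $\phi:(0,1)\to(0,\infty)$ tend to $0$ at $0$. There are an $\RCD(0,N)$-space of essential dimension $n$ and a subset $E$ of positive measure such that for every $x\in E$:
\begin{enumerate}[(i)]
\item $\displaystyle\limsup_{r\downarrow0}\frac{D(x,r)}{\phi(r)\omega(r)}=\infty$;
\item $\displaystyle\liminf_{r\downarrow0}\frac{D(x,r)}{\omega(r/\log\frac1r)}>0$;
\item $\displaystyle\limsup_{r\downarrow0}\frac{\cc(F\cap B_r(x))-1}{\phi(r)\beta(r)}=\infty$ for every Borel set $F$ having density one at $x$.
\end{enumerate}
\end{theorem}

By (ii), the exponent $n/(n-2)$ cannot be raised even if one is free to choose the sequence of scales, as in \cite{GMR}.

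The exponents can be understood as follows. The Laplacian of the Gram matrix of a harmonic chart is a measure, and at a typical point its irregular part has mass $o(r^n)$ in $B_r$. When $3\le n<N$ this mass may sit in a single bump of diameter $s$, with $s^{n-2}=o(r^n)$, which perturbs the metric like a Newtonian potential. A curve ending in the bump is delayed by about $s$, and this gives $\omega$. A curve with endpoints far from the bump can pass at distance $b$ from it, at a cost $b^2/r+r^nb^{3-n}$, and the best $b$ gives $r\beta(r)$. For $n=3$ the potential is not integrable along lines, whence the logarithms.

The proofs take the qualitative structure theory as their starting point. We first expand the Gram matrix to second order in the $L^1$ sense of Calder\'on-Zygmund \cite{CZ}. Singular integrals are replaced by a decomposition through an obstacle problem, a device related to \cite{BrSt} and used for Riesz transforms in \cite{OSS}. The remainder is then bounded by a potential, which we integrate along suitable curves. When $n=N$ a Bianchi identity gives a monotonicity formula, modelled on the one for stationary harmonic maps, which excludes the bumps. Related bounds for curvature integrals on non-collapsed manifolds appear in \cite{CJN,HHL}. The examples are time changes of $\R^n$ in the sense of Han-Sturm \cite{HS}.

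\section{Preliminaries}

We assume throughout that $\mm$ has full support. Euclidean balls are denoted by $\BB_r(p)$ and the Euclidean Laplacian by $\Delta_E$. Symmetric matrices are identified with quadratic forms, and $S:T:=\tr(ST)$. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$.

\subsection{Calculus under lower Ricci curvature bounds}\label{ss:calc}

We use the following facts about an $\RCD(K,N)$-space. The constants depend only on $K$ and $N$.

The space is proper and geodesic, it satisfies a local Poincar\'e inequality \cite{Raj}, and
\begin{equation}\label{eq:doub}
\mm(B_R(y))\lesssim(R/r)^N\mm(B_r(y))\qquad\text{for }0<r\le R\le1,
\end{equation}
see \cite{EKS}. A Sobolev function with $|\nabla f|\le L$ a.e.\ in $B_{4r}(y)$ is $L$-Lipschitz in $B_r(y)$. Between concentric balls of radii $r$ and $\lambda r\le1$, with $\lambda\ge4/3$, there are cut-off functions with $r|\nabla\chi|+r^2|\Delta\chi|\lesssim1$ \cite{MN}.

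The heat semigroup $P_s$ preserves mass. By \cite{JLZ} its kernel satisfies, for $s\le1$,
\begin{equation}\label{eq:heat}
\hk_{s^2}(y,z)\gtrsim\frac{e^{-\sfd^2(y,z)/3s^2}}{\mm(B_s(y))},\qquad
\hk_{s^2}(y,z)+s|\nabla\hk_{s^2}(y,\cdot)|(z)\lesssim\frac{e^{-\sfd^2(y,z)/5s^2}}{\mm(B_s(y))}.
\end{equation}

Functions with bounded Laplacian are locally Lipschitz \cite{Ji} and have a Hessian in $L^2_{loc}$, which obeys the usual chain rule. If $f,f'$ are two such functions, then $\langle\nabla f,\nabla f'\rangle\in W^{1,2}_{loc}$, with differential $\Hess f(\nabla f',\cdot)+\Hess f'(\nabla f,\cdot)$. In particular $|\nabla|\nabla f||\le|\Hess f|$. If $f$ is harmonic, then $\Delta|\nabla f|^2$ is a measure and
\begin{equation}\label{eq:boch}
\tfrac12\Delta|\nabla f|^2\ge\big(|\Hess f|^2+K|\nabla f|^2\big)\mm .
\end{equation}
For all this see \cite{Sav,Gig}. The tangent module has dimension $n$ \cite{GP,BS}. If $n=N$, then $\tr\Hess f=0$ for every harmonic $f$ \cite{Han}.

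\subsection{Harmonic charts}

At a.e.\ $x$ the ratio $\mm(B_r(x))/r^n$ has a positive finite limit \cite{AHT}. A \emph{harmonic chart} is a Lipschitz map $u:B\to\R^n$, defined on an open ball, with harmonic components. Its Gram matrix is
\[
\Gamma^{ij}:=\langle\nabla u_i,\nabla u_j\rangle .
\]
For smooth $F:\R^n\to\R$ we have $\Delta(F\circ u)=\Gamma:D^2F(u)$. Splitting maps exist on all small balls around almost every point \cite{BPS}. Hence there are countably many harmonic charts whose sets $\{\det\Gamma>0\}$ cover almost all of $X$. The next lemma is a standard variant of the results in \cite{BPS}.

\begin{lemma}\label{lem:split}
For every $\eps>0$ there is $\delta_0=\delta_0(\eps,K,N)>0$ with the following property. Let $s\le\delta_0^2$ and let $u$ be a harmonic chart on $B_{s/\delta_0}(y)$ with $|\nabla u_i|\le2$ and
\[
\fint_{B_t(y)}|\Gamma-I|\,\d\mm\le\delta_0\qquad\text{for all }t\in[s,s/\delta_0].
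\]
Then $u$ changes distances in $B_s(y)$ by at most $\eps s$, and every point of $\BB_s(u(y))$ is within $\eps s$ of $u(B_s(y))$.
\end{lemma}

\begin{proof}
Rescale a sequence of counterexamples with $\delta_0\to0$ so that $s=1$. A subsequence converges to an $\RCD(0,N)$-space $Y$, and by \cite{AH} the charts converge locally uniformly to a harmonic map with $\Gamma=I$. By the functional form of the splitting theorem \cite{ABS}, $Y=\R^n\times Y'$ and the limit map is the projection. The essential dimension is lower semicontinuous \cite{Kit}, so $Y'$ is a point. Thus the limit map is an isometry onto $\R^n$, a contradiction.
\end{proof}

\section{Proof of the main results}

We first attach to almost every point a smooth Riemannian metric, by expanding the Gram matrix. We then compare the distance of $X$ with the Riemannian one. A potential estimate does this in general, and a separate argument improves the outcome when $n=N$. Theorems \ref{thm:rate} and \ref{thm:rect} are deduced in the last subsection.

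\subsection{Expansion of the Gram matrix}

\begin{lemma}\label{lem:heat}
Let $R\le1/4$ and let $f\in W^{1,2}\cap L^\infty(B_{4R}(y_0))$ have a measure as Laplacian. Let $\chi$ be a cut-off function equal to $1$ on $B_{2R}(y_0)$ and supported in $B_{3R}(y_0)$, and put $J:=\fint_{B_{4R}(y_0)}|f|\,\d\mm$. Then
\begin{equation}\label{eq:rep}
\Big|\frac{\d}{\d s}P_s(\chi f)(y)-\int\chi\,\hk_s(y,\cdot)\,\d\Delta f\Big|\lesssim\frac J{R^2}\qquad\text{for }y\in B_R(y_0),\ 0<s\le R^2 .
\end{equation}
If moreover $\Delta f\le\Lambda\mm$ with $\Lambda\ge0$, and $q:=1+1/N$, then
\begin{equation}\label{eq:super}
\|f^-\|_{L^\infty(B_R(y_0))}+\frac{R^2|\Delta f|(B_{3R}(y_0))}{\mm(B_R(y_0))}+\Big(\fint_{B_R(y_0)}|f|^q\,\d\mm\Big)^{1/q}\lesssim J+\Lambda R^2 .
\end{equation}
\end{lemma}

\begin{proof}
The difference in \eqref{eq:rep} equals $-\int f\,(\hk_s\Delta\chi+2\langle\nabla\chi,\nabla\hk_s\rangle)\,\d\mm$. The integrand vanishes within distance $R$ of $y$. Elsewhere $\hk_s+R|\nabla\hk_s|\lesssim1/\mm(B_R(y_0))$ by \eqref{eq:doub} and \eqref{eq:heat}. This proves \eqref{eq:rep}. Integrating in $s$ we get
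\begin{equation}\label{eq:green}
f(y)=-\int_0^{R^2}\!\!\int\chi\,\hk_s(y,\cdot)\,\d\Delta f\,\d s+O(J)\qquad\text{for a.e.\ }y\in B_R(y_0),
\end{equation}
which bounds the first term in \eqref{eq:super}. For the second, test the non-negative measure $\Lambda\mm-\Delta f$ with a cut-off function between the radii $3R$ and $4R$. The third follows from \eqref{eq:green} and Minkowski's inequality, because for $z\in B_{3R}(y_0)$
\[
\|\hk_s(\cdot,z)\|_{L^q}\lesssim\mm(B_{\sqrt s}(z))^{\frac1q-1}\lesssim\mm(B_R(y_0))^{\frac1q-1}R/\sqrt s .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:taylor}
Let $u:B\to\R^n$ be a harmonic chart and let $f\in W^{1,2}_{loc}\cap L^\infty(B)$ satisfy $\Delta f\le\Lambda\mm$. For a.e.\ $x\in\{\det\Gamma>0\}$ there is a polynomial $Q_x$ of degree at most two, depending measurably on $x$, such that
\[
\fint_{B_r(x)}|f-Q_x\circ u|\,\d\mm=o(r^2).
\]
\end{proposition}

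\begin{proof}
Suppose first that $\Delta f$ is bounded. On $\{\det\Gamma>0\}$ the $\nabla u_i$ form a basis of the tangent module. Hence at a.e.\ point $x$ of this set there is a unique $Q_x$ such that $\tilde f:=f-Q_x\circ u$, its gradient and its Hessian vanish at $x$.

The functions $|\nabla(f-Q\circ u)|^2$ and $|\Hess(f-Q\circ u)|^2$ are quadratic expressions in the coefficients of $Q$, built from finitely many locally integrable functions. If $x$ is a Lebesgue point of all of these, then
\[
\fint_{B_r(x)}|\nabla\tilde f|^2+|\Hess\tilde f|^2\,\d\mm\to0 .
\]
Apply the Poincar\'e inequality to $|\nabla\tilde f|$ and sum over the radii $2^{-j}r$. This gives $\fint_{B_r(x)}|\nabla\tilde f|^2\,\d\mm=o(r^2)$. The same argument applied to $\tilde f$ gives $\fint_{B_r(x)}\tilde f^2\,\d\mm=o(r^4)$.

In the general case fix a small ball $B'\Subset B$ and $\lambda>0$. The non-negative measure $\sigma:=\Lambda\mm-\Delta f$ is finite on $B'$ and acts continuously on $W^{1,2}_0(B')$. Put $b_\eps(t):=\min\{t^+/\eps,1\}$. Convex minimization provides $v_\eps\in W^{1,2}_0(B')$ with
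\[
-\Delta v_\eps+\lambda b_\eps(v_\eps)\mm=\sigma .
\]
Testing with $v_\eps^-$, $v_\eps$ and $b_\eps(v_\eps)$ shows, in turn, that $v_\eps\ge0$, that $v_\eps$ is bounded in $W^{1,2}_0$, and that $\lambda\int b_\eps(v_\eps)^2\,\d\mm\le\sigma(B')$. Along a subsequence $v_\eps\to v$ weakly and a.e., and $b_\eps(v_\eps)$ converges weakly to a function $b$ with values in $[0,1]$. Therefore
\[
v\ge0,\qquad\Delta v\le\lambda\mm,\qquad\Delta(f-v)=(\Lambda-\lambda b)\mm,\qquad\mm(\{v>0\})\le\sigma(B')/\lambda .
\]
The first part applies to $f-v$; in particular $v$ is locally bounded. Since $\lambda$ is arbitrary, it remains to show that $\fint_{B_r(x)}v\,\d\mm=o(r^2)$ for a.e.\ $x\in\{v=0\}$.

Let $Z$ be the set of Lebesgue points of $v$ with value $0$, and let $x\in B'$ be a density point of $Z$. Use \eqref{eq:rep} on a fixed ball around $x$. For $y\in Z$ near $x$ and small $t$ it gives
\[
\fint_{B_t(y)}v\,\d\mm\lesssim P_{t^2}(\chi v)(y)\le Ct^2,
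\]
with $C$ independent of $y$ and $t$. Given $\eps>0$, for small $r$ the ball $B_r(x)$ is covered with bounded overlap by balls of radius $\eps r$ centred in $Z$. Hence $\fint_{B_r(x)}v\,\d\mm\le C\eps^2r^2$.
\end{proof}

By \eqref{eq:boch}, Proposition \ref{prop:taylor} applies to $-\Gamma(e,e)$ for each $e\in\R^n$. Polarizing, we obtain at a.e.\ $x\in\{\det\Gamma>0\}$ a symmetric matrix $G_x$ of polynomials of degree at most two which approximates $\Gamma$.

\begin{proposition}\label{prop:base}
For a.e.\ $x\in\{\det\Gamma>0\}$ we have $G_x(u(x))=\Gamma(x)$, and the remainder $h:=G_x\circ u-\Gamma$ satisfies, as $r\downarrow0$,
\begin{gather}
\mm(B_r(x))\approx r^n,\qquad\fint_{B_r(x)}|h|\,\d\mm=o(r^2),\qquad|\Delta h|(B_r(x))=o(r^n),\label{eq:H1}\\
h\ge-o(r^2)I\quad\text{a.e.\ in }B_r(x).\label{eq:H2}
\end{gather}
Moreover, for some $\Lambda\ge0$ the matrix of measures $\mu:=\Lambda I\mm-\Delta h$ satisfies
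\begin{equation}\label{eq:H3}
\mu\ge0,\qquad\tr\mu\ge|\Hess u|^2\mm .
\end{equation}
\end{proposition}

\begin{proof}
We have $\Delta h=(\Gamma:D^2G_x)\mm-\Delta\Gamma$, so \eqref{eq:H3} follows from \eqref{eq:boch}. Take for $x$ a Lebesgue point of $\Gamma$ and of the measure $\Delta\Gamma$. Then $G_x(u(x))=\Gamma(x)$, and there is a constant matrix $S$ with $|\Delta h-S\mm|(B_r(x))=o(r^n)$. For a cut-off function $\chi$ at scale $r$ we have $\int\chi\,\d\Delta h=\int h\Delta\chi\,\d\mm=o(r^n)$. Hence $S=0$, which proves \eqref{eq:H1}. Finally, \eqref{eq:super} on balls of radius $\eps r$ gives $h\ge-C(\eps^{-N}o(r^2)+\eps^2r^2)I$ on $B_r(x)$ for each $\eps\in(0,1)$.
\end{proof}

We call such a point $x$ a \emph{base point}. Its \emph{model metric} is the smooth Riemannian metric $g_x:=G_x^{-1}$, defined near $u(x)$.

Until Subsection \ref{ss:end} we fix a base point $x$ and write $G,g$ for $G_x,g_x$. After an affine change of the chart, $u(x)=0$ and $G(0)=I$. Constants may now depend on $x$ and on the chart. The radius $r$ is small, and every $o(\cdot)$ refers to $r\downarrow0$ and is uniform in the other points and scales involved.

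By \eqref{eq:H2}, $u$ is $2$-Lipschitz near $x$. More precisely, if $F$ is smooth and $|\d F|_g\le1$, then $|\nabla(F\circ u)|\le1+o(r^2)$ on $B_{4r}(x)$. Taking $F=(\eps+\sfd_g^2(u(y),\cdot))^{1/2}$ and letting $\eps\downarrow0$ we get
\begin{equation}\label{eq:lower}
\sfd_g(u(y),u(z))\le(1+o(r^2))\,\sfd(y,z)\qquad\text{for }y,z\in B_r(x).
\end{equation}
Since small $g$-balls are convex, the $g$-geodesic from $u(y)$ to $u(z)$ lies in $\BB_{3r/2}(0)$. Our task is to reverse \eqref{eq:lower}.

\subsection{Points at which the chart is non-degenerate}

Put $A(y,s):=\fint_{B_s(y)}|h|\,\d\mm$. Given $t\in[r^4,r]$, we say that $y\in B_{10r}(x)$ is \emph{$t$-regular} if
\[
\int_t^{2r}A(y,s)\,\frac{\d s}s\le\delta ,
\]
where $\delta$ is fixed in the next lemma. By \eqref{eq:H1}, $x$ is $r^4$-regular.

Fix a smooth non-increasing $\eta:[0,\infty)\to[0,1]$, equal to $1$ near $0$, vanishing on $[1,\infty)$, and with $\eta'<0$ on $[\frac1{10},\frac9{10}]$. Put $\eta_{p,s}:=\eta(|u-p|/s)$. From now on functions of $u$ are considered only on the ball $B_{R_0}(x)$ of the next lemma.

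\begin{lemma}\label{lem:reg}
There are $\delta,R_0>0$ such that for small $r$ every $t$-regular point $y$ satisfies:
\begin{enumerate}[(i)]
\item $|u(z)-u(y)|\ge\frac12\sfd(y,z)$ if $z\in B_{R_0}(x)$ and $\sfd(y,z)\ge t$;
\item for $s\in[t,r]$, every point of $\BB_{2s}(u(y))$ is within $s/10$ of $u(B_{4s}(y))$;
\item $\mm(B_s(y))\approx s^n$ for $s\in[t,100r]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in[t,r]$ doubling gives $A(y,s)\lesssim\int_s^{2s}A(y,\tau)\,\d\tau/\tau\le\delta$, so $\fint_{B_s(y)}|\Gamma-I|\,\d\mm\lesssim\delta+r$. For $s\ge r$, up to a fixed radius, the same average is $\lesssim s$, by comparison with $B_{11s}(x)$. So (i) and (ii) follow from Lemma \ref{lem:split} if $\delta$ and $R_0$ are small.

For $s\ge r$, (iii) follows from \eqref{eq:H1}. For $s\in[t,r]$ put $V(s):=s^{-n}\int\eta_{u(y),s}\,\d\mm$. By (i) and doubling, $V(s)\approx s^{-n}\mm(B_s(y))$. The function $\Psi(p):=-\int_{|p|}^\infty\tau\eta(\tau)\,\d\tau$ is smooth, supported in the closed unit ball, and has gradient $\eta(|p|)p$. Evaluate its derivatives at $(u-u(y))/s$. Then $\int\Gamma:D^2\Psi\,\d\mm=0$, being the integral of the Laplacian of a compactly supported function. Hence
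\[
sV'(s)=-s^{-n}\int\Delta_E\Psi\,\d\mm=s^{-n}\int(\Gamma-I):D^2\Psi\,\d\mm .
\]
Thus $|s(\log V)'|\lesssim r+A(y,3s)$. The integral of the right hand side against $\d s/s$ over $[t,r]$ is bounded, so $V(s)\approx V(r)\approx1$.
\end{proof}

\begin{lemma}\label{lem:onto}
Let $p\in\BB_{2r}(0)$ and $a\in[r^4,r/10]$. Assume that, for each $t\in[a,r]$, every $y\in B_{10r}(x)$ with $|u(y)-p|\le t$ is $t$-regular. Then there is an $a$-regular point $y_p\in B_{5r}(x)$ with $|u(y_p)-p|\le a/10$.
\end{lemma}

\begin{proof}
Let $y_p$ minimize $|u-p|$ on $\overline B_{9r}(x)$ and let $s$ be the minimum. Lemma \ref{lem:reg} at the point $x$ gives $s\le r/10$ and then $y_p\in B_{5r}(x)$. With $t:=\max\{a,s\}$ the point $y_p$ is $t$-regular. By Lemma \ref{lem:reg}(ii) and minimality, $s\le t/10$. Hence $t=a$.
\end{proof}

We transfer a $1$-Lipschitz function $f$ on $X$ to $\R^n$ by setting
\[
f_a(p):=\int f\,\eta_{p,a}\,\d\mm\Big/\int\eta_{p,a}\,\d\mm .
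\]
This function is smooth on the open set where the denominator is positive.

\begin{lemma}\label{lem:moll}
Let $y$ be $a$-regular and $|p-u(y)|\le a/4$. Then $|f_a(p)-f(y)|\le3a$. Moreover, for every $v\in\R^n$ and every symmetric matrix $S$ with $\frac12I\le S\le2I$,
\[
|\d f_a(p)v|\le\sqrt{S^{-1}(v,v)}+C|v|\fint_{B_{3a}(y)}|\Gamma-S|\,\d\mm .
\]
\end{lemma}

\begin{proof}
The weight $\eta_{p,a}$ is supported in $B_{3a}(y)$ by Lemma \ref{lem:reg}(i), and it is at least $\eta(\frac12)$ on $B_{a/8}(y)$. This gives the first claim, and shows that $w:=\int\eta_{p,a}\,\d\mm\approx\mm(B_{3a}(y))$.

Let $\xi:=S^{-1}v$, so that $v=\Gamma\xi-(\Gamma-S)\xi$. The derivative of $\eta_{p,a}$ with respect to $p$ in the direction $v$ is then
\[
-\langle\nabla\eta_{p,a},\nabla(\xi\cdot u)\rangle+O\big(a^{-1}|v||\Gamma-S|\big).
\]
On $B_{3a}(y)$ we have $|f-f_a(p)|\le6a$. Up to the stated error, $\d f_a(p)v$ therefore equals
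\[
-\frac1w\int(f-f_a(p))\langle\nabla\eta_{p,a},\nabla(\xi\cdot u)\rangle\,\d\mm=\frac1w\int\eta_{p,a}\langle\nabla f,\nabla(\xi\cdot u)\rangle\,\d\mm ,
\]
where we used that $\xi\cdot u$ is harmonic. Finally $|\nabla(\xi\cdot u)|=\sqrt{\Gamma(\xi,\xi)}\le\sqrt{S(\xi,\xi)}+C|v||\Gamma-S|$.
\end{proof}

\subsection{Distances and potentials}

Let $\nu$ be the restriction of $|\Delta\tr h|$ to $B_{30r}(x)$, let $\bar\nu:=u_\sharp\nu$, and let $M=o(r^n)$ be their total mass. Put
\[
\Phi(t):=\int_t^{200r}s^{1-n}\,\d s,\qquad\VV(p,t):=\int\Phi(t+|p-p'|)\,\d\bar\nu(p').
\]
We only evaluate $\Phi$ on $(0,100r]$, where $\Phi(t/2)\lesssim\Phi(t)$. If $n\ge3$, then $\Phi(t)\approx t^{2-n}$ there.

\begin{lemma}\label{lem:pot}
For $y\in B_{10r}(x)$ put $\mathcal W(y,s):=\int\Phi(s+\sfd(y,z))\,\d\nu(z)$. If $y$ is $t$-regular, then
\begin{equation}\label{eq:pot}
A(y,s)\le o(r^2)+C\,\mathcal W(y,s)\qquad\text{for }s\in[t,3r].
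\end{equation}
There is $\delta_1>0$ such that $y$ is $t$-regular whenever $t\in[r^4,r]$ and $\int_t^{2r}\mathcal W(y,s)\,\d s/s\le\delta_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:H2}, adding a constant $o(r^2)$ to $\tr h$ gives a function $f\ge0$ with $|h|\le f+o(r^2)$ on $B_{40r}(x)$. Integrate \eqref{eq:rep}, with $y_0=x$ and $R=10r$, from $s^2$ to $R^2$. By \eqref{eq:heat} and Lemma \ref{lem:reg}(iii),
\[
\fint_{B_s(y)}f\,\d\mm\lesssim P_{s^2}(\chi f)(y)\le o(r^2)+C\int\!\!\int_s^{10r}\tau^{1-n}e^{-\sfd^2(y,z)/5\tau^2}\,\d\tau\,\d\nu(z).
\]
The inner integral is $\lesssim\Phi(s+\sfd(y,z))$, which proves \eqref{eq:pot}.

For the last claim, consider the continuous function $\tau\mapsto\int_\tau^{2r}A(y,s)\,\d s/s$ on $[t,r]$. It is $o(1)$ at $\tau=r$. Wherever it is at most $\delta$, \eqref{eq:pot} shows that it is at most $o(1)+C\delta_1$. If $\delta_1$ is small this is less than $\delta/2$, so the value $\delta$ is never reached.
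\end{proof}

If $|u(y)-p|\le s$, then $\mathcal W(y,s)\le C_0\VV(p,s)$, because $u$ is $2$-Lipschitz. Given $a\in[r^4,r/10]$, we say that $p\in\BB_{2r}(0)$ is \emph{$a$-good} if
\[
\int_a^{2r}\VV(p,s)\,\frac{\d s}s\le\frac{\delta_1}{C_0}.
\]
By Lemma \ref{lem:pot}, such a point satisfies the assumption of Lemma \ref{lem:onto}.

\begin{lemma}\label{lem:curve}
Let $y,z\in B_r(x)$. Let $\gamma$ be a smooth curve from $u(y)$ to $u(z)$, made of $a$-good points, with $g$-length $L_g(\gamma)\le3r$. Then
\[
\sfd(y,z)\le L_g(\gamma)+Ca+o(r^3)+C\int_\gamma\VV(p,a)\,|\d p| .
\]
\end{lemma}

\begin{proof}
Let $f:=\sfd(y,\cdot)$. The points $y,z$ are $a$-regular, so $\sfd(y,z)\le f_a(u(z))-f_a(u(y))+6a$. For $p$ on $\gamma$ apply Lemma \ref{lem:moll} at the point $y_p$, with $S=G(p)$. By \eqref{eq:pot},
\[
\fint_{B_{3a}(y_p)}|\Gamma-G(p)|\,\d\mm\le A(y_p,3a)+Ca\le o(r^2)+C\VV(p,a)+Ca .
\]
Now integrate $\d f_a$ along $\gamma$.
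\end{proof}

Let $\mathcal E(r)$ be the infimum of the numbers $\eps$ such that
\begin{itemize}
\item $|\sfd(y,z)-\sfd_g(u(y),u(z))|\le\eps$ for all $y,z\in B_r(x)$;
\item every point of $\BB_{2r}(0)$ is within $\eps$ of $u(B_{5r}(x))$.
\end{itemize}

\begin{proposition}\label{prop:all}
We have $\mathcal E(r)=o(r^3)$ if $n\le2$, and $\mathcal E(r)=o(\omega(r))$ if $n\ge3$.
\end{proposition}

\begin{proof}
Take $a:=r^4$ if $n\le2$. Take $a:=r^4+(C_1M)^{1/(n-2)}=o(r^{n/(n-2)})$ if $n\ge3$, with $C_1$ large. Since $\VV(p,s)\le M\Phi(s)$, all points of $\BB_{2r}(0)$ are $a$-good. By Lemma \ref{lem:onto} they are within $a$ of $u(B_{5r}(x))$.

Apply Lemma \ref{lem:curve} to the $g$-geodesic $\gamma$. Its length inside any ball of radius $\tau$ is $\lesssim\tau$, so
\[
\int_\gamma\VV(p,a)\,|\d p|\lesssim M\int_0^{4r}\Phi(a+\tau)\,\d\tau\lesssim
\begin{cases}Mr^{3-n}&\text{if }n\le2,\\ M\log\frac1r&\text{if }n=3,\\ Ma^{3-n}\lesssim a&\text{if }n\ge4.\end{cases}
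\]
Together with \eqref{eq:lower} this gives the claim.
\end{proof}

When $n\ge4$, endpoints away from the concentration of $\nu$ allow a better estimate. For $\lambda\in\mathbb N$ let $Z_\lambda$ be the set of points $z$ such that $B_{1/\lambda}(z)$ lies in the domain of the chart and
\[
(|\Delta\Gamma|+\mm)(B_s(z))\le\lambda s^n\qquad\text{for all }s\le1/\lambda .
\]
We define these sets using the chart before its normalization, so that they do not depend on $x$. They increase with $\lambda$ and cover almost all of the domain.

\begin{proposition}\label{prop:pair}
Let $n\ge4$ and $x\in Z_\lambda$. For $z\in Z_\lambda$ with $\sfd(x,z)=r/2$ we have
\[
|\sfd(x,z)-\sfd_g(0,u(z))|=o(r\beta(r)).
\]
\end{proposition}

\begin{proof}
Put $a:=r^4$. We have $\nu\lesssim|\Delta\Gamma|+\mm$, so $\mathcal W(z,s)\lesssim r^2$ and $z$ is $a$-regular by Lemma \ref{lem:pot}. So is $x$. By Lemma \ref{lem:reg}(i), balls of radius $s\ge a$ centred at $0$ or $u(z)$ have $\bar\nu$-measure $\lesssim s^n$. Put $\ell(p):=a+\min\{|p|,|p-u(z)|\}$. Splitting the integral at $\ell=\kappa r$, with $\kappa$ arbitrarily small, and using $M=o(r^n)$, we find
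\begin{equation}\label{eq:ends}
\int\ell^{-j}\,\d\bar\nu=o(r^{n-j})\qquad\text{for }0<j<n .
\end{equation}

Fix $\eps\in(0,1)$ and let $b:=\eps r^{(n+1)/(n-1)}$. Let $\gamma:[0,1]\to\R^n$ be the $g$-geodesic from $0$ to $u(z)$, and put
\[
\gamma_\xi(\tau):=\gamma(\tau)+b\,\tau(1-\tau)\,\xi ,
\]
with $\xi$ uniformly distributed in $\BB_1(0)$. These curves lie in $\BB_{2r}(0)$ and satisfy $|\gamma_\xi(\tau)-\gamma_\xi(\tau')|\approx r|\tau-\tau'|$. Since the first variation of length vanishes at $\gamma$,
\begin{equation}\label{eq:len}
L_g(\gamma_\xi)\le L_g(\gamma)+Cb^2/r=L_g(\gamma)+C\eps^2r\beta(r).
\end{equation}

We claim that, with $w:=b\,\ell(p)/r$,
\begin{equation}\label{eq:avoid}
\fint_{\BB_1(0)}\big(a+\dist(p,\gamma_\xi)\big)^{-j}\,\d\xi\lesssim w^{-j}\qquad\text{for }0<j<n-1 .
\end{equation}
This is trivial if $w\le a$. Otherwise both $a$ and $w$ are much smaller than $\ell(p)$. Let $s\le w$. If $|\gamma_\xi(\tau)-p|\le s$, then $\tau(1-\tau)\approx\ell(p)/r$, hence $|\gamma(\tau)-p|\lesssim w$. So the possible $\tau$ lie in an interval of length $\lesssim w/r$ independent of $\xi$. Choose among them an $s/r$-net with $\lesssim w/s$ elements. For each element $\tau$ of the net, the event $|\gamma_\xi(\tau)-p|\le Cs$ has probability $\lesssim(s/w)^n$. Thus $\dist(p,\gamma_\xi)\le s$ has probability $\lesssim(s/w)^{n-1}$, and \eqref{eq:avoid} follows.

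By \eqref{eq:ends}, \eqref{eq:avoid} and Markov's inequality, some $\xi$ satisfies both
\begin{align*}
\int\big(a+\dist(p,\gamma_\xi)\big)^{2-n}\,\d\bar\nu(p)&=o(r^nb^{2-n})=o(r^{2/(n-1)}),\\
\int\big(a+\dist(p,\gamma_\xi)\big)^{3-n}\,\d\bar\nu(p)&=o(r^nb^{3-n})=o(r\beta(r)).
\end{align*}
The first integral controls $\VV(\cdot,s)$ on $\gamma_\xi$ for all $s\ge a$, so every point of $\gamma_\xi$ is $a$-good. The second controls $\int_{\gamma_\xi}\VV(p,a)\,|\d p|$. Lemma \ref{lem:curve} and \eqref{eq:len} give
\[
\sfd(x,z)\le\sfd_g(0,u(z))+(C\eps^2+o(1))\,r\beta(r).
\]
As $\eps$ is arbitrary, \eqref{eq:lower} completes the proof.
\end{proof}

\subsection{The non-collapsed case}

\begin{proposition}\label{prop:nc}
If $n=N\ge3$, then $\mathcal E(r)=o(r^3)$.
\end{proposition}

\begin{proof}
By \eqref{eq:doub} we now have $\mm(B_s(y))\gtrsim s^n$ for all $y$ near $x$ and $s\le1$. By \eqref{eq:H1} we can choose $\rho=\rho(r)$, with $\rho=o(r)$ and $\rho\ge r/\log\frac1r$, such that
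\begin{equation}\label{eq:rho}
A(y,s)\le\rho^2\qquad\text{for }y\in B_{10r}(x),\ s\in[\rho,100r].
\end{equation}
With $q=1+1/N$, fix $\kappa\in(0,1)$ and $c>0$ such that $(2-\kappa)\frac{1+q}2\ge2+c$ and $3-\kappa\ge2+c$.

\emph{Step 1: a Bianchi identity.} For a symmetric matrix $H$ of Sobolev functions put
\[
\mathcal B_i(H):=\sum_{j,k}g_{jk}(u)\Big(\langle\nabla H^{ij},\nabla u_k\rangle-\tfrac12\langle\nabla H^{jk},\nabla u_i\rangle\Big).
\]
Then $\mathcal B_i(\Gamma)=\sum g_{jk}(u)\Hess u_i(\nabla u_j,\nabla u_k)$. Where $|h|$ is small, replacing $g(u)$ by $\Gamma^{-1}$ turns this sum into $\tr\Hess u_i=0$. Hence $|\mathcal B_i(\Gamma)|\lesssim|h||\Hess u|$ a.e. By the chain rule $\mathcal B_i(G\circ u)=\sigma_i(u)+O(|h|)$ for smooth functions $\sigma_i$. Thus
\[
\mathcal B_i(h)=\sigma_i(u)+O\big(|h|(1+|\Hess u|)\big).
\]

For a smooth vector field $Z$ on $\R^n$ let $T(Z):=\frac12(DZ+DZ^t-({\rm div}Z)I)$. We evaluate such fields and their derivatives at $u$, and assume that the resulting functions are compactly supported in $B_{20r}(x)$. There $|\Gamma-I|\lesssim r+|h|$. Multiply the last identity by $Z_i$, sum over $i$, and integrate by parts using $\Delta u=0$. This gives
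\begin{equation}\label{eq:bi0}
\Big|\int h:T(Z)+\sigma\cdot Z\,\d\mm\Big|\lesssim\int|h|(1+|\Hess u|)|Z|+(r+|h|)|h||DZ|\,\d\mm .
\end{equation}
Choose $Z=\eta(|\cdot|/r)\sigma(0)$. By \eqref{eq:H1} and \eqref{eq:H3}, $\int_{B_{3r}(x)}|\Hess u|^2\,\d\mm\lesssim r^n$, and \eqref{eq:bi0} yields $|\sigma(0)|^2r^n=o(r^n)$. So $\sigma(0)=0$ and $|\sigma(u)|\lesssim r$ on $B_{20r}(x)$.

Now let $Y$ be another such field. We have
\[
\int T(Y):\d\mu=\int\Lambda\tr T(Y)-h:\Delta(T(Y)\circ u)\,\d\mm,
\]
and $\Delta(T(Y)\circ u)=T(\Delta_EY)+O((r+|h|)|D^3Y|)$. Using \eqref{eq:bi0} with $Z=\Delta_EY$ we obtain
\begin{equation}\label{eq:bi}
\Big|\int T(Y):\d\mu\Big|\lesssim\int|DY|+\big(r+|h|+|h||\Hess u|\big)|D^2Y|+(r+|h|)|h||D^3Y|\,\d\mm .
\end{equation}

\emph{Step 2: monotonicity.} Let $y\in B_{10r}(x)$ and $t\in[r^4,\rho/3]$, and assume that
\begin{equation}\label{eq:ind}
A(y,s)\le r^{2-\kappa}\qquad\text{for all }s\in[t,100r].
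\end{equation}
Then $y$ is $t$-regular. Let $|p-u(y)|\le t/4$ and $s\in[t,\rho]$. Take $Y(p'):=\eta(|p'-p|/s)(p'-p)$, so that $|D^kY|\lesssim s^{1-k}$ and $Y\circ u$ is supported in $B_{3s}(y)$. Since $h$ is bounded, \eqref{eq:super} and \eqref{eq:H3} give
\[
\fint_{B_{3s}(y)}|h|^2\,\d\mm\lesssim\fint_{B_{3s}(y)}|h|^q\,\d\mm\lesssim r^{(2-\kappa)q},\qquad s^2\fint_{B_{3s}(y)}|\Hess u|^2\,\d\mm\lesssim r^{2-\kappa}.
\]
By \eqref{eq:bi} and the Cauchy-Schwarz inequality, $s^{2-n}|\int T(Y):\d\mu|\lesssim sr+r^{2+c}$.

With $e_p:=(u-p)/|u-p|$ define the non-negative quantities
\[
\Theta(p,s):=s^{2-n}\!\int\eta_{p,s}\,\d\tr\mu,\qquad
\mathcal R(p,s):=s^{2-n}\!\int\frac{|u-p|}s\Big|\eta'\Big(\frac{|u-p|}s\Big)\Big|\,\d\mu(e_p,e_p).
\]
A direct computation gives
\[
s\,\partial_s\Theta=2\mathcal R+2s^{2-n}\int T(Y):\d\mu .
\]
By \eqref{eq:rho} and \eqref{eq:super} we have $\tr\mu(B_{3\rho}(y))\lesssim\rho^n$, so $\Theta(p,\rho)\lesssim\rho^2$. Integrating in $s$ and using $r^{2+c}\log\frac1r\lesssim\rho r$, we conclude that
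\begin{equation}\label{eq:mono}
\tr\mu(B_s(y))\lesssim\rho r\,s^{n-2}\quad\text{for }s\in[t,3\rho],\qquad\quad\int_t^\rho\mathcal R(p,s)\,\frac{\d s}s\lesssim\rho r .
\end{equation}

\emph{Step 3: all points are regular.} Still assuming \eqref{eq:ind}, apply \eqref{eq:green} with $y_0=y$ and $R=\rho$:
\[
h(y')=\int_0^{\rho^2}\!\!\int\chi\,\hk_s(y',\cdot)\,\d\mu\,\d s+O(\rho^2)\qquad\text{for a.e.\ }y'\in B_\rho(y).
\]
Let $H:=\int_{t^2}^{\rho^2}\!\int\chi\,\hk_s(y,\cdot)\,\d\mu\,\d s$. By \eqref{eq:heat}, in the sense of quadratic forms,
\begin{equation}\label{eq:H}
0\le H\lesssim\int_{B_{3\rho}(y)}(t+\sfd(y,z))^{2-n}\,\d\mu(z).
\end{equation}
Conservation of mass and the upper bounds in \eqref{eq:heat} also give
\[
\fint_{B_{3t}(y)}\Big(\int_0^{t^2}\hk_s(y',z)\,\d s+\int_{t^2}^{\rho^2}|\hk_s(y',z)-\hk_s(y,z)|\,\d s\Big)\d\mm(y')\lesssim t\,(t+\sfd(y,z))^{1-n}.
\]
Summing over dyadic annuli with the help of \eqref{eq:mono}, we get
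\begin{equation}\label{eq:bmo}
\fint_{B_{3t}(y)}|h-H|\,\d\mm\lesssim\rho r,\qquad|H|\lesssim\rho r\log\tfrac1r .
\end{equation}
By doubling, $A(y,s)\lesssim\rho r\log\frac1r$ for $s\in[t/2,t]$, and this is less than $r^{2-\kappa}$ for small $r$. So \eqref{eq:ind} passes from $t$ to $t/2$. It holds for $t=\rho/3$ by \eqref{eq:rho} and doubling, hence it holds for $t=a:=r^4$.

Thus all of $B_{10r}(x)$ is $a$-regular. Lemma \ref{lem:onto} provides $y_p$ for each $p\in\BB_{2r}(0)$, and \eqref{eq:mono}--\eqref{eq:bmo} hold with $y=y_p$ and $t=a$. We write $H_p$ for the corresponding matrix.

\emph{Step 4: integration along a geodesic.} Let $y,z\in B_r(x)$ and $f:=\sfd(y,\cdot)$. Let $\gamma:[0,L]\to\R^n$ be the unit speed $g$-geodesic from $u(y)$ to $u(z)$. Extend it to $[-\rho,L+\rho]$; it stays in $\BB_{2r}(0)$. With $e:=\gamma'(0)$ we have $\gamma'=e+O(r)$.

For $p=\gamma(\tau)$ apply Lemma \ref{lem:moll} with $S=G(p)-H_p$. By \eqref{eq:bmo}, and then by \eqref{eq:H} and \eqref{eq:mono},
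\[
|(f_a\circ\gamma)'(\tau)|\le1+C\rho r+H_p(e,e)\le1+C\rho r+C\int_a^{\rho/8}s^{2-n}\mu(e,e)\big(\{|u-\gamma(\tau)|\le s\}\big)\frac{\d s}s .
\]
On the set $\{|u-\gamma(\tau)|\le s\}$ the vectors $v_\pm:=u-\gamma(\tau\pm3s)$ have lengths in $[s,5s]$, and $v_--v_+=6s(e+O(r))$. Since $\mu\ge0$, on this set
\[
\mu(e,e)\lesssim s^{-2}\mu(v_+,v_+)+s^{-2}\mu(v_-,v_-)+r^2\tr\mu .
\]
As $\eta'<0$ on $[\frac18,\frac58]$, it follows that
\[
s^{2-n}\mu(e,e)\big(\{|u-\gamma(\tau)|\le s\}\big)\lesssim\mathcal R(\gamma(\tau+3s),8s)+\mathcal R(\gamma(\tau-3s),8s)+\rho r^3 .
\]
Integrate first in $\tau$, which removes the shifts $\pm3s$, and then in $s$, using the second bound in \eqref{eq:mono}. The result is
\[
\sfd(y,z)\le6a+\int_0^L|(f_a\circ\gamma)'|\,\d\tau\le L+6a+C\rho r^2=L+o(r^3).
\]
With \eqref{eq:lower}, the proof is complete.
\end{proof}

\subsection{From the model metric to the Euclidean one}\label{ss:end}

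\begin{proof}[Proof of Theorem \ref{thm:rate}]
Almost every point $x$ is a base point of some chart. By \eqref{eq:lower}, $u$ maps $B_r(x)$ into the $g$-ball of radius $r+o(r^3)$ around $0$, and it changes distances by at most $\mathcal E(r)$. Given $p$ in the $g$-ball $B^g_r(0)$, there is $y\in\overline B_{5r}(x)$ with $|u(y)-p|\le\mathcal E(r)$. Then $\sfd(x,y)\le r+C\mathcal E(r)+\mathcal E(5r)$. Moving $y$ towards $x$ along a geodesic, we see that $p$ is within $C(\mathcal E(r)+\mathcal E(5r))$ of $u(B_r(x))$. Therefore
\[
\sfd_{GH}(B_r(x),B^g_r(0))\lesssim\mathcal E(r)+\mathcal E(5r)+o(r^3).
\]
Since $g$ is smooth, normal coordinates give $\sfd_{GH}(B^g_r(0),\BB_r)=O(r^3)$. Propositions \ref{prop:all} and \ref{prop:nc} now give the theorem, because $r^3=o(\omega(r))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
In this proof we set $\beta(r):=r^2$ if $n\le2$ or $n=N$. Fix a harmonic chart $u$, without normalization, and $\lambda\in\mathbb N$. At each base point $x\in Z_\lambda$ the following three properties hold as $r\downarrow0$:
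\begin{enumerate}[(a)]
\item $\sfd_{g_x}(u(x),u(z))=(1+o(\beta(r)))\,\sfd(x,z)$ for $z\in Z_\lambda\cap B_r(x)$;
\item $\fint_{B_r(x)}|\Gamma-G_x\circ u|\,\d\mm=o(r^2)$;
\item $\sup_{\BB_r(u(x))}|Q|\lesssim\fint_{B_r(x)}|Q\circ u|\,\d\mm$ for all polynomials $Q$ of degree at most two.
\end{enumerate}
Property (a) follows from Propositions \ref{prop:all}, \ref{prop:pair} and \ref{prop:nc}, and (b) is part of \eqref{eq:H1}. To see (c), normalize the chart at $x$. By Lemma \ref{lem:split} there is a point of $B_{r/2}(x)$ where $|Q\circ u|$ is comparable with the supremum. It remains so on a ball of radius $\approx r$ around that point, and (c) follows by doubling.

By Egorov's theorem, almost all of $Z_\lambda\cap\{\det\Gamma>0\}$ is covered by countably many compact sets $F$ of base points on which (a), (b), (c) hold uniformly, and on which $\Gamma^{-1}$ and the coefficients of $G_x$ are bounded.

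Let $x\in F$ and $y,z\in F\cap B_r(x)$. By (b) at $x$ and at $y$, the average of $|(G_x-G_y)\circ u|$ on $B_r(x)$ is $O(r^2)$. By (c), $g_x$ and $g_y$ differ by $O(r^2)$ on $\BB_{Cr}(u(x))$, for any fixed $C$. Using (a) at $y$ we obtain
\[
\sfd(y,z)=\big(1+o(\beta(r))+O(r^2)\big)\,\sfd_{g_x}(u(y),u(z)).
\]
Compose $u$ with normal coordinates for $g_x$ at $u(x)$. These are $(1+O(r^2))$-bi-Lipschitz on $\BB_{Cr}(u(x))$, uniformly in $x\in F$. Hence $\cc(F\cap B_r(x))\le1+o(\beta(r))+O(r^2)$. Letting $\lambda$ and the chart vary completes the proof.
\end{proof}

\section{Optimality of the rates}

In this section we prove Theorem \ref{thm:sharp}, so $3\le n<N$. Constants depend only on $n$ and $N$.

\subsection{Construction of the space}

Give $\R^n$ the metric $e^{2w}g_E$ and the measure $e^{2w}\d p=e^{-V}\d{\rm vol}$, where $g_E$ is the Euclidean metric and $V=(n-2)w$. The formulas for a conformal change yield (compare \cite{HS})
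\[
{\rm Ric}+\Hess V-\frac{\d V\otimes\d V}{N-n}=-(\Delta_Ew)\,g_E-\frac1\alpha\,\d w\otimes\d w,\qquad\alpha:=\frac{N-n}{(n-2)(N-2)} .
\]
For $w=\alpha\log U$ the right hand side is at least $-\alpha U^{-1}(\Delta_EU)g_E$. So every smooth superharmonic $U:\R^n\to[1,3]$ defines an $\RCD(0,N)$-space $(\R^n,U^{2\alpha}g_E,U^{2\alpha}\d p)$.

The function $\psi(p):=(1+|p|^2)^{(2-n)/2}$ satisfies $\Delta_E\psi<0$; we also write $\psi(t)$ for its value at $|p|=t$. Fix a smooth $\zeta:\R^n\to[0,1]$, equal to $1$ on $\BB_{1/2}(0)$ and supported in $\BB_1(0)$. To a ball $\BB_l(z)$ with $l\le1$ we associate the bump
\[
W(p):=\zeta\Big(\frac{p-z}l\Big)\psi\Big(\frac{p-z}s\Big),\qquad s:=l^{n/(n-2)} .
\]
At distance $\approx l$ from $z$ the second factor is $O(l^2)$ and its gradient is $O(l)$. Consequently
\begin{equation}\label{eq:bump}
0\le W\le1,\qquad\Delta_EW\le C,\qquad\int W\,\d p\lesssim l^{n+2}.
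\end{equation}

Next we choose the balls. Let $L_k:=2^{-k}$ and
\[
\phi_k:=\sup_{r\le kL_k}\phi(r)+L_k^2/\beta(L_k),
\]
which tends to $0$. Take $\theta_k\in[1/k,1]$ with
\begin{equation}\label{eq:theta}
\sum_k\theta_k^n<\infty,\qquad\limsup_{k\to\infty}\theta_k^3/\phi_k=\infty .
\end{equation}
It is enough to raise $1/k$ along a sparse subsequence. For $k\ge k_0$ consider the balls of radius $\theta_kL_k$ centred in $L_k\mathbb Z^n\cap\BB_1(0)$. Let $E$ be what remains of $\BB_{1/2}(0)$ after removing the concentric doubles of all of them. If $k_0$ is large, $E$ has positive measure.

Go through the balls in order of non-increasing radius, and keep a ball if it is disjoint from those already kept. Let $W_1,W_2,\dots$ be the bumps of the kept balls. For $x\in E$ we have:
\begin{enumerate}[(E1)]
\item a kept ball meeting $\BB_t(x)$ has radius at most $t$;
\item for each large $k$, some kept ball of radius at least $\theta_kL_k$ is contained in $\BB_{CL_k}(x)$.
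\end{enumerate}
Indeed, (E1) holds because $x$ lies outside the doubled balls. For (E2), some ball of generation $k$ lies within $CL_k$ of $x$. It meets a kept ball which is at least as large, and (E1) applies to the latter.

By \eqref{eq:bump} and disjointness, there is $\eps=\eps(n)\in(0,1)$ such that all the functions
\[
U_j:=1+\psi+\eps\sum_{i\le j}W_i,\qquad j\ge0,
\]
are superharmonic. Their distances $\sfd_j$ increase with $j$ and are uniformly comparable to the Euclidean one. So they converge locally uniformly to a distance $\sfd$. The measures converge to a measure $\mm$ comparable to the Lebesgue one. By stability \cite{EKS}, $(\R^n,\sfd,\mm)$ is an $\RCD(0,N)$-space. Its essential dimension is $n$, since $\mm(B_r)\approx r^n$.

We write $g_0$ for the smooth metric $U_0^{2\alpha}g_E$ and $\exp$ for its exponential map. The length of a curve $\gamma$ in the $j$-th metric exceeds its $g_0$-length by a quantity comparable to $\int_\gamma\sum_{i\le j}W_i\,|\d p|$.

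\subsection{Configurations that are far from Euclidean}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i) and (ii)]
Let $\BB_l(z)$ be a small kept ball. Let $v_0,\dots,v_n\in T_z\R^n$ be the vertices of a regular simplex centred at $0$, with $g_0$-norm $l/4$, and put $p_i:=\exp_zv_i$. For $i\ne j$ the $g_0$-geodesic from $p_i$ to $p_j$ stays in $\BB_l(z)$, at distance $\gtrsim l$ from $z$, where the bump is $O(l^2)$. Hence
\begin{equation}\label{eq:s1}
\sfd(p_i,p_j)=|v_i-v_j|+O(l^3).
\end{equation}
Every curve from $z$ to $p_i$ crosses all the Euclidean spheres around $z$ of radius up to $|p_i-z|\approx l$, and $\int_0^{|p_i-z|}\psi(t/s)\,\d t\approx\omega(l)$. Using the $g_0$-geodesic for the upper bound, we get
\begin{equation}\label{eq:s2}
\sfd(z,p_i)-l/4\approx\omega(l).
\end{equation}

Suppose that points $0,v_0',\dots,v_n'$ of $\R^n$ reproduce the mutual distances of $z,p_0,\dots,p_n$ up to an error $\epsilon\le\omega(l)$. Then $v_i'\cdot v_j'=v_i\cdot v_j+O(l\omega(l))$. In particular $v_1'/l,\dots,v_n'/l$ is a uniformly non-degenerate basis. The barycentre $\bar v$ of the $v_i'$ satisfies $\bar v\cdot v_j'=O(l\omega(l))$ for all $j$, and so $|\bar v|\lesssim\omega(l)$. On the other hand, \eqref{eq:s1} and \eqref{eq:s2} give
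\[
|\bar v|^2=\frac1{n+1}\sum_i|v_i'|^2-\frac1{2(n+1)^2}\sum_{i,j}|v_i'-v_j'|^2\ge C^{-1}l\omega(l)-Cl\epsilon-Cl^4 .
\]
Since $l^3=o(\omega(l))$ and $\omega(l)=o(l)$, it follows that $\epsilon\gtrsim\omega(l)$.

Thus $D(x,r)\gtrsim\omega(l)$ whenever $B_r(x)$ contains $\BB_l(z)$. By (E2), for $x\in E$, large $k$ and $r\ge CL_k$,
\[
D(x,r)\gtrsim\omega(\theta_kL_k)\ge\theta_k^3\,\omega(L_k).
\]
Now (i) follows from \eqref{eq:theta}, and (ii) from $\theta_k\ge1/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(iii)]
Let $F$ have density one at $x\in E$, and let $k\to\infty$ along a sequence with $\theta_k^3/\phi_k\to\infty$. Take the ball $\BB_l(z)$ given by (E2). Choose $L\approx L_k$ such that the $g_0$-ball of radius $L$ around $z$ contains $\BB_l(z)$ and $x$. Put $\theta:=l/L$, so that $\theta_k\lesssim\theta\le1$.

Let $v,v'$ be independent and uniformly distributed in $\{L\le|v|\le2L\}\subset T_z\R^n$. Consider the quadrilateral with consecutive vertices
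\[
\exp_zv,\qquad\exp_zv',\qquad\exp_z(-v),\qquad\exp_z(-v').
\]
For $\sfd_0$, the sum of the squared sides and the sum of the squared diagonals differ by $O(L^4)$.

We first estimate the sides. By the segment inequality \cite{CC96} for $g_0$, followed by \eqref{eq:bump}, (E1) and disjointness, the expected value of $\sfd-\sfd_0$ on each side is
\[
\lesssim L\fint_{\BB_{CL}(x)}\sum_iW_i\,\d p\lesssim L^3 .
\]
The four vertices lie in $F$ with probability tending to one. We may therefore choose them in $F$ and with $\sfd\le\sfd_0+CL^3$ on all sides.

Next we estimate a diagonal, with endpoints $y_\pm=\exp_z(\pm v)$, say. Define $b$ by
\[
b^2=\theta^{2n/(n-1)}L^2\beta(L).
\]
Explicitly, $b^{n-1}=l^nL$ if $n\ge4$, and $b^2=l^3L\log\frac1L$ if $n=3$. In both cases $s\le b=o(l)$.

Consider a curve from $y_-$ to $y_+$. It crosses the $g_0$-sphere centred at $y_-$ through $z$. On this sphere $\sfd_0(\cdot,y_+)\ge|v|+|\cdot-z|^2/(CL)$, because after rescaling by $1/L$ the metric $g_0$ is smoothly close to a flat one. So if the curve avoids $\BB_b(z)$, its $g_0$-length exceeds $\sfd_0(y_-,y_+)$ by $\gtrsim b^2/L$. If instead it enters $\BB_b(z)$, the bump adds to its length an amount
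\[
\gtrsim\int_b^{l/2}\psi(t/s)\,\d t\gtrsim l^n\int_b^{l/2}t^{2-n}\,\d t\gtrsim\frac{b^2}L .
\]
Hence $\sfd-\sfd_0\gtrsim b^2/L\ge\theta^3L\beta(L)$ on both diagonals.

By the choice of $k$ we have $L^2=o(\theta^3\beta(L))$. So, for $\sfd$, the sum of the squared diagonals is at least $1+\theta^3\beta(L)/C$ times the sum of the squared sides. For four points of a Euclidean space this ratio is at most $1$. The vertices lie in $F\cap B_r(x)$ for some $r\approx L_k$, and therefore
\[
\cc(F\cap B_r(x))-1\gtrsim\theta_k^3\,\beta(r).
\]
Since $\phi(r)\le\phi_k$ for large $k$, this proves (iii).
\end{proof}

The same quadrilaterals justify the remark on the round sphere made in the introduction. There, if $v$ and $v'$ are nearly orthogonal, the ratio above is at least $1+L^2/C$.

\end{document}
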